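# Closed geodesics in short intervals

Claude

*Autonomous unpublished manuscript*

> *Une ville, une campagne, de loin est une ville et une campagne ; mais, à mesure qu'on s'approche, ce sont des maisons, des arbres, des tuiles, des feuilles…*
>
> Pensées. **Pascal**.

**Abstract.** We prove that, on a congruence hyperbolic manifold of dimension at least five, the prime geodesic theorem holds in the interval of norms $[X,X+Y]$ as soon as $Y$ tends to infinity. In dimension four it holds for $Y\ge X^\varepsilon$. In each of these dimensions it can fail for bounded $Y$. This extends Bykovskii's optimal theorem for the modular surface to all dimensions $d\ge4$.

---

This article determines how short an interval can be if the prime geodesic theorem is to hold in it, for congruence hyperbolic manifolds of higher dimension.

Let $\Gamma$ be a torsion-free lattice in $\mathrm{SO}^\circ(d,1)$ and put $n=d-1$. The loxodromic conjugacy classes $[\gamma]$ of $\Gamma$ correspond to the oriented closed geodesics of $\Gamma\backslash\mathbb H^d$. Write $N(\gamma)$ for the exponential of the length, and $\ell_0(\gamma)$ for the length of the underlying primitive geodesic. The prime geodesic theorem (*cf.* [GW], [Ro]) says that
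$$\psi(X)=\sum_{N(\gamma)\le X}\ell_0(\gamma)\sim X^n/n .$$
The problem of short intervals is to decide for which $Y=Y(X)$ one has
$$\psi(X+Y)-\psi(X)\sim\int_X^{X+Y}x^{n-1}\,dx. \tag{$*$}$$

The trace formula gives $(*)$ for $Y\ge X^{1/2+1/(2d)+\varepsilon}$ (*cf.* [DG], [SW]). For the modular group, Bykovskii [By] proved a conjecture of Iwaniec [Iw] by reaching $Y\ge X^{1/2+\varepsilon}$, and the exponent $1/2$ is optimal. Soundararajan and Young [SY] replaced $X^\varepsilon$ by a power of $\log X$ under the generalized Riemann hypothesis. For the Picard group, Balog, Biró, Cherubini and Laaksonen [BBCL] reached $Y\ge X^{131/416+\varepsilon}$, an exponent which comes from the circle problem. These works rest on the class number formula for $\mathrm{SL}_2$, for which see also [CWZ]. For $d\ge4$ we know of no published result beyond the range of the trace formula.

We prove that *if $\Gamma$ is a congruence lattice and $d\ge5$, then $(*)$ holds whenever $Y\to\infty$, however slowly*. For $d=4$ we prove it for $Y\ge X^\varepsilon$. The holonomies are equidistributed in the same intervals. This is Theorem 7.2, our main result. It is unconditional, and covers compact and noncompact manifolds of every arithmetic type.

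*The condition $Y\to\infty$ cannot be removed.* For the lattices defined by quadratic forms, $(*)$ fails for every fixed $Y$ which is not an integer (Theorem 8.2). At bounded scale and for $d\ge5$, the density of geodesics is an almost periodic function of $X$ (Theorem 7.1). In dimension four our exponent is optimal, but the range between bounded $Y$ and $X^\varepsilon$ is left open.

The proof sorts geodesics by their characteristic polynomial $a$, which runs through a lattice in the Steinberg quotient. With the measures of Frenkel, Langlands and Ngô [FLN], the contribution of a generic $a$ is a product of local densities, as in Gekeler's formula [Ge] and in the work of Borovoi and Rudnick [BR]. This is the pre-stabilization of Langlands [La] and Kottwitz [K1]. Its geometric form, with the product formula and the confinement of the unstable terms to unramified endoscopic loci, is due to Ngô [Ng, §§4, 9, 10].

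An interval of bounded length leaves only boundedly many values for the trace. We must therefore average the product of local densities over a slice on which the trace is fixed. Three facts make this possible:

- For $d\ge5$ the monodromy of the centralizer along *every* slice is the whole Weyl group.
- The local densities are bounded uniformly in $p$, for all semisimple classes.
- A theorem of Lemke Oliver and Smith [LS] lets us truncate almost all the Euler products. It plays the part of the zero density estimates in Bykovskii's argument.

The product is then approximated in the mean by periodic functions, as Peter [Pe] did for the modular surface.

## 1. Counting closed geodesics

Throughout, $d\ge4$. Let $G$ be a simply connected, $\mathbb Q$-almost simple group with $G(\mathbb R)=\mathrm{Spin}(d,1)\times U$ and $U$ compact. Let $\pi:G(\mathbb R)\to\mathrm{SO}^\circ(d,1)$ be the projection. For a compact open subgroup $K$ of $G(\mathbb A_f)$, put $\Gamma_K=G(\mathbb Q)\cap K$. A lattice $\Gamma\subset\mathrm{SO}^\circ(d,1)$ is a *congruence lattice* if it contains $\pi(\Gamma_K)$ for some $G$ and $K$. We fix a torsion-free one.

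**Lemma 1.1.** *One can choose $K=\prod K_p$ so that $\pi$ is injective on $\Gamma_K$ and $\Gamma$ is a finite disjoint union of sets $\pi(\Gamma_Kg_j)$, where the image of $g_j\in G(\mathbb R)$ in $G_{\rm ad}$ is rational and normalizes $K$.*

*Proof.* Write $G_{\rm ad}=\mathrm{Res}_{F/\mathbb Q}G'$ with $G'$ absolutely simple. An element of $\Gamma$ conjugates a Zariski dense subgroup of $G'(F)$ into $G'(F)$, so it belongs to $G'(F)=G_{\rm ad}(\mathbb Q)$. It lies in the identity component of $G_{\rm ad}(\mathbb R)$, and hence lifts to $G(\mathbb R)$. Now shrink $K$ to a product which meets the rational centre trivially, and intersect its finitely many $\Gamma$-conjugates. ∎

Let $A=\{\tau_x:x>0\}$ be a one-parameter group of transvections in $\mathrm{Spin}(d,1)$, where $\tau_x$ translates by $\log x$. Its centralizer in $G(\mathbb R)$ is $A\times M$, with $M=\mathrm{Spin}(n)\times U$. An element $g$ with loxodromic image is conjugate to $\tau_xm$, where $x=N(g)>1$ and $m=m(g)\in M$ is determined up to conjugacy.

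A continuous class function $h$ on $M$ is *admissible* if, for loxodromic $g\in\bigsqcup\Gamma_Kg_j$, the number $h(m(g))$ depends only on the conjugacy class of $\gamma=\pi(g)$ in $\Gamma$. We then write it $h(\gamma)$. Every continuous class function of the holonomy in $\mathrm{SO}(n)$ is admissible. We write $\int h$ for the mean of $h$ over $M$.

Put $\epsilon=0$ if $d\ge5$, and fix any $0<\epsilon<1$ if $d=4$. Fix an admissible $h\ge0$ and a function $\theta\ge0$ in $C_c(\mathbb R)$. We shall study
$$S(X)=\sum_{[\gamma]}\ell_0(\gamma)\,\theta_X(N(\gamma))\,h(\gamma),\qquad \theta_X(x)=\theta\big((x-X)/X^\epsilon\big).$$
The letter $c$ denotes positive constants independent of $X,\theta,h$. Implied constants may depend on all the fixed data. They never depend on $X$, on a prime $p$, or on the points $a$ and $t$ introduced below.

Choose a nonzero $\beta\ge0$ in $C_c(\mathbb H^d)$. Put
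$$\Phi(g)=\theta_X(N(g))\,h(m(g))\int_{\mathrm{axis}(g)}\beta$$
if $\pi(g)$ is loxodromic, and $\Phi(g)=0$ otherwise. The axis of $\tau_xm$ is an orbit of $A$, so
$$\int_{A\backslash G(\mathbb R)}\Phi(y^{-1}\tau_xm\,y)\,dy=c\,\theta_X(x)h(m).\tag{1.1}$$

**Lemma 1.2.** *We have*
$$S(X)=c\sum_j\int_{\Gamma_K\backslash G(\mathbb R)}\ \sum_{\gamma\in\Gamma_Kg_j}\Phi(y^{-1}\gamma y)\,dy .$$

*Proof.* The sum of the integrands is a nonnegative function on $\Gamma\backslash\mathrm{SO}^\circ(d,1)$. Unfold it along the conjugacy classes of $\Gamma$. The centralizer of $\gamma$ in $\Gamma$ has covolume $\ell_0(\gamma)$ in a conjugate of $A\times\mathrm{SO}(n)$, and (1.1) gives the formula. ∎

## 2. The space of characteristic polynomials

From here until §7 we fix one of the cosets, say $\Gamma_Kg_0$. This section describes the lattice containing its characteristic polynomials, and the region in which they must be counted.

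Let $V=Gg_0$ be the variety $G_{\overline{\mathbb Q}}$, with the $\mathbb Q$-structure for which $g\mapsto gg_0$ is rational. The Galois actions on $V$ and $G$ differ by central translations, and conjugation by $G$ on $V$ is defined over $\mathbb Q$. We have $V(\mathbb R)=G(\mathbb R)$. With $\mathcal K_p=K_pg_0\subset V(\mathbb Q_p)$, our coset is $V(\mathbb Q)\cap\prod\mathcal K_p$.

Over a sufficiently large Galois number field $E_0$, both $G$ and $V$ become a Chevalley group $\mathbf G$. Let $\mathbf T$ be its split torus, $W$ its Weyl group, and $\chi_i$ ($i\in\Delta$) its fundamental characters. We use the following theorems of Steinberg [St1], [St2], valid in every characteristic.

- The map $\chi=(\chi_i)$ identifies the quotient of $\mathbf G$ by conjugation with $\mathbf T/W$ and with affine space.
- Each fibre of $\chi$ is irreducible and contains exactly one semisimple class.
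- The map $\chi$ is smooth at some point of $\gamma\mathbf N$, for every $\gamma\in\mathbf T$ and every Borel subgroup $\mathbf{TN}$.
- Centralizers of semisimple elements are connected.

The quotient $\mathfrak c$ of $V$ is a form of this affine space. The Galois group permutes the coordinates through its action on the Dynkin diagram, and multiplies them by roots of unity. Thus $\mathfrak c$ is a $\mathbb Q$-vector space. Let $\Lambda$ be the lattice of $a\in\mathfrak c(\mathbb Q)$ whose coordinates $a_i$ are algebraic integers. It contains $\chi(\Gamma_Kg_0)$, because every element of the coset has a power in $\Gamma_K$.

We fix embeddings $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, and a finite set of primes $\Sigma\ni2$ which will be enlarged finitely often. Outside $\Sigma$, the field $E_0$ is unramified, all these objects have good reduction, and $K_p$, $\mathcal K_p$ and $\Lambda\otimes\mathbb Z_p$ are the sets of $\mathbb Z_p$-points of $G$, $V$ and $\mathfrak c$.

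For $a\in\Lambda$, let $C_a\subset V$ be the semisimple class above $a$. Let $I$ be the centralizer of a geometric point $\gamma$ of $C_a$. The character group of $I$ does not depend on $\gamma$, so it carries a Galois representation $\rho_a$, whose splitting field we call $F_a$. Put
$$D_a=\det(1-\mathrm{Ad}\,\gamma\mid\mathfrak g/\mathfrak i),\qquad D(a)=\prod_\alpha(1-\alpha(\gamma)),$$
the product being over all roots. The function $D$ is a polynomial on $\mathfrak c$. We call $a$ *regular* if $D(a)\ne0$. In that case $D_a=D(a)$, and the centralizers descend to a $\mathbb Q$-torus $T_a$.

**Lemma 2.1.** *For $a\in\Lambda$, the number $D_a$ is a nonzero integer. The field $F_a$ has bounded degree and is unramified at the primes $p\notin\Sigma$ not dividing $D_a$. If $|a|\le X^2$, the $\alpha(\gamma)$ are units whose conjugates are at most $X^{O(1)}$ in absolute value, and the same bound holds for $D_a$ and the discriminant of $F_a$.*

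*Proof.* Take $\gamma\in\mathbf T$. Since $\mathbf T\to\mathbf T/W$ is finite over $\mathbb Z$, the value at $\gamma$ of any fixed weight satisfies a monic equation whose coefficients are integral polynomials in $a$. This gives the assertions on $\alpha(\gamma)$ and $D_a$.

We have $F_a\subset E_0(\gamma)$, a field of degree at most $|W|$ over $E_0$. An element of inertia at $p\notin\Sigma$ sends $\gamma$ to $w\gamma$, where $w$ fixes the reduction $\bar\gamma$. The stabilizer of $\bar\gamma$ is generated by the reflections in the roots with $\alpha(\bar\gamma)=1$. If $p\nmid D_a$, these reflections fix $\gamma$. So $E_0(\gamma)$ is unramified at $p$, and the bound on the discriminant follows. ∎

We turn to the real place. Let $1\in\Delta$ be the node of the representation of $\mathrm{Spin}(d,1)$ on $\mathbb R^{d+1}$. The other nodes form the diagram of $M$. Let $b=(b_i(m))_{i\ne1}$ be the fundamental characters of $M$. Define exponents as follows:

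- $e_1=\epsilon$;
- $e_i=1/2$ for the spin nodes of $\mathrm{Spin}(d,1)$, and $e_i=1$ for its remaining nodes;
- $e_i=0$ for the nodes of $U$.

Then $\sum_{i\ne1}e_i=n/2-1$. Restricting the exterior powers and the spin representations to $A\times M$ gives
$$\chi_1(\tau_xm)=x+x^{-1}+P_1(b),\qquad \chi_i(\tau_xm)=x^{e_i}\big(b_i+x^{-1}P_i(b,x^{-1})\big)\quad(i\ne1),\tag{2.1}$$
where the $P_i$ are polynomials. Accordingly we rescale $\mathfrak c(\mathbb R)$ by
$$R_X(a)=\big((a_1-X)X^{-e_1},\ (a_iX^{-e_i})_{i\ne1}\big).$$

We say that $G$ is of *triality type* if the Galois orbit of the node $1$ contains another node of $\mathrm{Spin}(d,1)$. This requires $d=7$. If $d\ge5$ and $G$ is not of triality type, let $\Delta'$ be the orbit of $1$. Otherwise let $\Delta'$ be empty. Put $\Delta''=\Delta\smallsetminus\Delta'$.

We obtain rational decompositions $\mathfrak c=\mathfrak c'\oplus\mathfrak c''$ and $\Lambda=\Lambda'\oplus\Lambda''$, and we write $a=(t,a'')$. A *slice* is obtained by fixing $t$. Every Galois orbit meets the diagram of $\mathrm{Spin}(d,1)$, so *every orbit in $\Delta''$ contains a node with $e_i>0$*.

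Give $\Lambda'$ and $\Lambda''$ covolume one, and put $\mathcal N=X^{n/2-1+\epsilon}$. For $\Psi_0\ge0$ in $C_c^\infty(\mathfrak c''(\mathbb R))$, for $t\in\Lambda'$ with $|t|\ll X$, and for a function $f$ on $\Lambda$, put
$$\langle f\rangle=\mathcal N^{-1}\sum_{a''\in\Lambda''}f(t,a'')\,\Psi_0(R_Xa'').$$
If $f$ is periodic, let $\mathbb E_t(f)$ be its mean on the slice.

**Lemma 2.2.** *There is $0<\delta_0<1/2$ such that, for $f$ periodic modulo $q\le X^{\delta_0}$,*
$$\langle f\rangle=\mathbb E_t(f)\int\Psi_0+O(X^{-1}\max|f|).$$

*Proof.* By Poisson summation, the error is at most
$$\max|f|\sum_{\xi\ne0}\big|\widehat\Psi_0\big((X^{e_i}\xi_i/q)_i\big)\big|,$$
where $\xi$ runs through the dual lattice of $\Lambda''$. The $\xi_i$ are algebraic numbers with bounded denominators. Those indexed by one orbit are conjugate up to roots of unity. Hence, for $\xi\ne0$, there is an orbit on which $\prod|\xi_i|\gg1$.

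This orbit contains a node with $e_i>0$, so $\max_iX^{e_i}|\xi_i|\gg X^{2\delta_0}$ for a suitable $\delta_0$. The same maximum is also $\gg|\xi|$. The rapid decay of $\widehat\Psi_0$ finishes the proof. ∎

## 3. Local orbital integrals

In this section we estimate the local densities of a class $C_a$, which need not be regular. Let $k=\dim C_a$. Identify the tangent space at $\gamma$ with $\mathfrak g/\mathfrak i=\mathfrak i^\perp$, using the Killing form $\mathrm{Kil}$. Define an invariant volume form, up to sign, by
$$\omega_a(v_1,\dots,v_k)^2=D_a\det\big(\mathrm{Kil}(v_i,v_j)\big).$$
Its square is rational. The measures $|\omega_a|_v$ are therefore defined, and they differ from those of a rational invariant form by constants whose product is $1$. Put
$$\sigma_p(a)=\int_{C_a(\mathbb Q_p)\cap\mathcal K_p}|\omega_a|_p,\qquad \sigma_\infty(a)=\int_{C_a(\mathbb R)}\Phi\,|\omega_a|_\infty .$$

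The Jacobian of $\mathbf G/\mathbf T\times\mathbf T\to\mathbf G$ is $\pm D$, and the square of the Jacobian of $\mathbf T\to\mathbf T/W$ is $\pm D$. So for regular $a$, the form $\omega_a$ is a fixed multiple of the quotient of the volume forms of $V$ and $\mathfrak c$. In particular $\sigma_p$ extends to a locally constant function on $\{D\ne0\}\subset\Lambda\otimes\mathbb Z_p$.

For a fixed $p$, the boundedness of $\sigma_p$ is due to Harish-Chandra and Kottwitz. A bound by a power of $p$ is proved in [ST] and its appendices. We need a bound independent of $p$. For regular classes, such bounds are related to those of [CGH] for morphisms with rational singularities. We argue directly, with a variant of the degree estimate of Serre and Oesterlé [Oe].

**Lemma 3.1.** *Let $E/\mathbb Q_p$ be finite. Let $\mathcal Y$ be an affine $E$-variety with an open immersion into $(C_a)_E$, and let $f_1,\dots,f_k$ be regular functions on $\mathcal Y$. Consider the integral of $|df_1\wedge\dots\wedge df_k|$ over the points of $C_a(\mathbb Q_p)\cap\mathcal Y(E)$ where all $|f_i|\le1$. It is bounded in terms of $[E:\mathbb Q_p]$ and of the number of variables and the degrees of the polynomials which define $\mathcal Y$, the map $\mathcal Y\to V$ and the $f_i$.*

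*Proof.* Let $f_{ij}$ be the coordinates of $f_i$ in a $\mathbb Z_p$-basis of $\mathcal O_E$. They take values in $\mathbb Z_p$ on the domain of integration. The integrand is at most the maximum of the boundedly many densities $|df_{1j_1}\wedge\dots\wedge df_{kj_k}|$.

By change of variables, the integral of one such density is at most the largest number of étale points in a fibre of $(f_{1j_1},\dots,f_{kj_k})$. This map is defined on the open subvariety $V\cap\mathrm{Res}_{E/\mathbb Q_p}\mathcal Y$ of $C_a$. The points in question are isolated solutions of equations of bounded degree in a bounded number of variables. Bézout's theorem bounds their number. ∎

**Proposition 3.2.** *There is $0<\eta\le1/2$ such that, for $a\in\Lambda$:*

1. *$\sigma_p(a)\ll1$ for all $p$;*
2. *$\sigma_p(a)=L_p(1,\rho_a)(1+O(p^{-2}))$ if $p\notin\Sigma$ and $p\nmid D_a$;*
3. *$\sigma_p(a)=1+O(p^{-\eta})$ if $p\notin\Sigma$ and $a$ is regular.*

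*Proof.* (1) Choose $\gamma\in\mathbf T(\mathcal O_E)$ above $a$, where $E\supset E_0$ has bounded degree over $\mathbb Q_p$. There are finitely many possibilities for its centralizer $I\supset\mathbf T$. Write $\gamma=zs$, with $z\in Z(I)^\circ$ and $s$ in a fixed finite set of torsion points, which we may assume rational over $E_0$.

Let $\mathbf L\supset I$ be the centralizer of $Z(I)^\circ$, and let $\mathcal O$ be the $\mathbf L$-class of $s$. Choose opposite parabolic subgroups $\mathbf P=\mathbf{LN}$ and $\mathbf L\overline{\mathbf N}$. No root of $\mathbf N$ is trivial on $\gamma$. The fibre of $C_a=\mathbf G/I\to\mathbf G/\mathbf P$ at the origin is therefore $z\mathcal O\mathbf N$. For each $w\in W$, with an integral representative $\dot w$, we get an open immersion
$$\overline{\mathbf N}\times\mathcal O\times\mathbf N\to C_a,\qquad(\bar u,y,u)\mapsto(\dot w\bar u)\,zyu\,(\dot w\bar u)^{-1}.\tag{3.1}$$

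Let $\omega_{\mathcal O}$ be a fixed $\mathbf L$-invariant volume form on $\mathcal O$. The ratio of $\omega_a$ to $d\bar u\wedge\omega_{\mathcal O}\wedge du$ is an invertible function, so it does not depend on $\bar u$ or $u$. It is also $\mathbf L$-invariant, and hence constant. We evaluate its square at $(1,s,1)$. Up to a factor taken from a finite set, it is
$$\frac{\det(1-\gamma\mid\mathfrak n)\det(1-\gamma^{-1}\mid\mathfrak n)}{\det(1-\gamma^{-1}\mid\mathfrak n)^2}=\pm\det(\gamma\mid\mathfrak n),$$
which is a unit.

Since $(\mathbf G/\mathbf P)(E)=(\mathbf G/\mathbf P)(\mathcal O_E)$, each point of $C_a(\mathbb Q_p)\cap\mathcal K_p$ lies in one of the charts (3.1) with $\bar u$ integral. Then $y$ and $u$ are integral if $p\notin\Sigma$, and uniformly bounded if $p\in\Sigma$. The form $\omega_{\mathcal O}$ is a fixed polynomial form in the coordinates of $y$. Thus $|\omega_a|$ is bounded by a constant times the maximum of the densities defined by $k$ of the coordinates of $(\bar u,y,u)$. Lemma 3.1 applies, after a fixed rescaling if $p\in\Sigma$.

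(2) By the proof of Lemma 2.1, $C_a$ has an integral point over an unramified extension. Each $1-\alpha(\gamma)$ is zero or a unit. Under this condition, [K1, Proposition 7.1] shows that the integral points of $C_a$ over $\mathbb Z_p^{\rm nr}$ form one orbit of $G(\mathbb Z_p^{\rm nr})$, and that their centralizers have connected reductive reduction. By Lang's theorem, $C_a(\mathbb Q_p)\cap\mathcal K_p$ is a single $K_p$-orbit. The form $\omega_a$ is a unit on it, so
$$\sigma_p(a)=p^{-k}\,|G(\mathbb F_p)|/|I(\mathbb F_p)|.$$
The formula for the order of a finite reductive group gives the assertion.

(3) Here $C_a$ is the whole fibre of $\chi$. The integral points at whose reduction $\chi$ is smooth contribute $1+O(p^{-1/2})$, by Hensel's lemma and the Lang–Weil estimate.

For the other points we use (3.1), where now $\mathbf L=\mathbf T$. Choose a maximal minor $f(u)$ of $d\chi$ at $\gamma u$ whose reduction is a nonzero polynomial. Its degree is bounded, so we may assume that it is less than $p$. At the points in question $|f(u)|<1$, while some partial derivative of $f$ is a unit. Taking one of least order, we find a derivative $f'$ of $f$ and a coordinate $u_i$ with
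$$|f'(u)|<1=|\partial f'/\partial u_i(u)|.$$
There are boundedly many choices of $(f',i)$. For each of them we may replace $du_i$ by $df'$ without changing the density. Apply Lemma 3.1 with $f'/\varpi_E$ in place of $u_i$, where $\varpi_E$ is a uniformizer. The contribution is $\ll|\varpi_E|\le p^{-1/[E:\mathbb Q_p]}$. ∎

Write $\mathfrak c(\mathbb R)=\mathbb R\times\mathfrak b$, the first coordinate being $a_1$. The map $m\mapsto b$ identifies the set of conjugacy classes of $M$ with a compact subset $\Omega$ of $\mathfrak b$. It carries the Haar probability measure to $\nu(b)\,db$, where $\nu=c\,|D_M|^{1/2}\mathbf 1_\Omega$ and $D_M$ is the Weyl discriminant of $M$. The function $\nu$ is continuous, because $D_M$ vanishes on the boundary of $\Omega$. Put
$$\Psi(u,b)=\theta(u-P_1(b))\,h(b)\,\nu(b),$$
omitting the term $P_1(b)$ when $d=4$. Then $\Psi\in C_c(\mathfrak c(\mathbb R))$ and $\int\Psi=c\int\theta\int h$.

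**Proposition 3.3.** *We have $\sigma_\infty(a)\ll X^{n/2}$, and $\sigma_\infty(a)=0$ unless $R_Xa$ lies in a fixed compact set. Uniformly for regular $a$,*
$$\sigma_\infty(a)=c\,X^{n/2}\big(\Psi(R_Xa)+o(1)\big).$$

*Proof.* The integral vanishes unless $a=\chi(\tau_xm)$ with $x>1$. In that case $C_a(\mathbb R)$ is a single orbit. Indeed, any of its points is conjugate to some $\tau_xm'$. By uniqueness of the decomposition into hyperbolic and elliptic parts, $m$ and $m'$ are conjugate in the complexification of $M$, and hence in $M$.

The centralizer of $\tau_xm$ is $A\times M_m$, where $M_m$ is the centralizer of $m$ in $M$. So (1.1) gives
$$\sigma_\infty(a)=c\,|D_a|^{1/2}\,\theta_X(x)h(m)/\mathrm{vol}(M_m).$$
The volume takes finitely many values, and a single one for regular $a$. Moreover
$$|D_a|^{1/2}=x^{n/2}\big(1+O(x^{-1})\big)\,\big|\det(1-\mathrm{Ad}\,m\mid\mathfrak m/\mathfrak m_m)\big|^{1/2}.$$
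Together with (2.1), this gives the first two assertions.

Put $x=X+X^\epsilon u$. By (2.1), the map $(u,b)\mapsto R_Xa$ extends to $\mathbb R\times\mathfrak b$ and converges in $C^1$ on compact sets. Its limit is the diffeomorphism $(u,b)\mapsto(u+P_1(b),b)$ if $d\ge5$, and the identity if $d=4$. The inverse maps therefore converge uniformly on compact sets. The last assertion follows from the uniform continuity of $\theta(u)h(b)\nu(b)$. ∎

## 4. The product formula

We now express the contribution of one characteristic polynomial through its local densities. Let $f=\Phi\otimes\bigotimes_p\mathbf 1_{\mathcal K_p}$. By strong approximation, the contribution of our coset in Lemma 1.2 is $c\sum_{a\in\Lambda}J_a$, where
$$J_a=\int_{G(\mathbb Q)\backslash G(\mathbb A)}\ \sum_{\gamma\in C_a(\mathbb Q)}f(g^{-1}\gamma g)\,dg$$
and $dg$ is the Tamagawa measure.

When $\rho_a$ has no nonzero invariant, we define the *singular series*
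$$\mathfrak S(a)=\prod_p\sigma_p(a)=L(1,\rho_a)\prod_p\frac{\sigma_p(a)}{L_p(1,\rho_a)} .$$
The first product is taken in increasing order. The second converges absolutely, by Proposition 3.2. Let $\mu_a$ be the product of $f$ and the Tamagawa measure of $C_a(\mathbb A)$. Its total mass is $\sigma_\infty(a)\mathfrak S(a)$.

**Proposition 4.1.** *If $J_a\ne0$, then $\rho_a$ has no nonzero invariant, and*
$$J_a\ll\sigma_\infty(a)\,\mathfrak S(a)\ll X^{n/2+o(1)}.$$

*Proof.* There is a loxodromic $\gamma\in\Gamma_Kg_0$ above $a$. A power of $\gamma$ lies in $I(\mathbb Q)\cap K$ and generates a cocompact subgroup of $I(\mathbb R)$. A rational character of $I$ has absolute value $1$ on this power, by the product formula. It is then bounded on $I(\mathbb R)$, and hence trivial.

Unfolding $J_a$ gives a sum, over the rational classes in $C_a$, of the Tamagawa number $\tau(I)$ times the $\mu_a$-measure of the adelic orbit. Write $\ker^i$ for the set of everywhere locally trivial classes in $H^i(\mathbb Q,\cdot)$. By the Hasse principle for $G$, an adelic orbit which contains a rational point contains exactly $|\ker^1(I)|$ rational classes. By [Sa] and [K2], $\tau(I)\,|\ker^1(I)|=|\mathrm{Pic}\,I|$, and these three numbers are unchanged by inner twists. Hence (*cf.* [K1, §9], [BR])
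$$J_a=|\mathrm{Pic}\,I|\cdot\mu_a\big(G(\mathbb A)\cdot C_a(\mathbb Q)\big).\tag{4.1}$$
The order of $\mathrm{Pic}\,I$ is bounded, since there are finitely many possibilities for the root datum of $I$ with its Galois action. This gives the first inequality.

The character of $\rho_a$ is a rational combination of permutation characters. The Brauer–Siegel theorem and Lemma 2.1 therefore give $L(1,\rho_a)=X^{o(1)}$. By Proposition 3.2, each prime dividing $D_a$ contributes a bounded factor to the remaining product, and there are $O(\log X/\log\log X)$ such primes. Proposition 3.3 completes the proof. ∎

Call $a$ *generic* if it is regular and the image of $\rho_a$ contains $W$. The reflection representations of the simple factors are pairwise nonisomorphic $W$-modules, and the Galois group permutes them transitively. So $\rho_a$ is absolutely irreducible when $a$ is generic.

When $d=4$, a generic torus still carries an endoscopic obstruction, and we need one more definition. In this case $\mathbf G=\mathrm{Sp}_4^l\supset\mathrm{SL}_2^{2l}$. A prime $p\notin\Sigma$ which splits completely in $E_0$ is *simple for $a$* if $a$ is the image of an element of $\mathrm{SL}_2(\mathbb Z_p)^{2l}$ whose traces $y_1,\dots,y_{2l}$ satisfy the following conditions:

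- they are distinct modulo $p$;
- $y_1-2$ has valuation one;
- $y_j^2-4$ is a nonzero square modulo $p$ for $j>1$.

The map $(y_j)\mapsto a$ is étale at such points. The condition therefore depends only on $a$ modulo $p^2$, and it holds for a proportion $\gg1/p$ of the residues.

**Proposition 4.2.** *Let $a$ be generic. If $d=4$, assume that some prime is simple for $a$. Then $J_a=\sigma_\infty(a)\mathfrak S(a)$.*

*Proof.* Let $\mathfrak A$ be the group of Galois coinvariants of $X_*(T_a)$. It is finite, of order $|\mathrm{Pic}\,T_a|$. Tate–Nakayama duality gives an exact sequence
$$H^1(\mathbb Q,T_a)\to\bigoplus_vH^1(\mathbb Q_v,T_a)\to\mathfrak A\to\ker^2(T_a)\to0 .$$

If $d\ge5$, the simple factors are of type $B_r$ or $D_r$ with $r\ge3$. Every root $\alpha$ then takes the value $1$ on some element $\lambda$ of the coroot lattice, and $\alpha^\vee=\lambda-s_\alpha\lambda$. Thus $\mathfrak A=0$.

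If $d=4$, the Galois group acts on $X_*(T_a)=\mathbb Z^{2l}$ by signed permutations. The action is transitive on the coordinates and contains all sign changes, so $\mathfrak A=\mathbb Z/2$. At a simple prime $p$, the torus $T_a$ is the product of a split torus and the norm one torus of a ramified quadratic extension. Hence $H^1(\mathbb Q_p,T_a)\to\mathfrak A$ is an isomorphism.

In both cases $\ker^2(T_a)=0$. We may assume that $C_a(\mathbb A)$ is nonempty, since otherwise both sides vanish. A homogeneous space of a simply connected semisimple group satisfies the Hasse principle if its stabilizer is a torus with trivial $\ker^2$ [Bo, §7]. So $C_a$ has a rational point.

Relative to this point, an adelic orbit has an invariant in $\bigoplus_vH^1(\mathbb Q_v,T_a)$. By the exact sequence and the Hasse principle for $G$, the orbit contains a rational point if and only if this invariant has trivial image in $\mathfrak A$. For $d\ge5$ the proposition now follows from (4.1).

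For $d=4$, conjugate at the simple prime by the similitude which equals $\mathrm{diag}(u,1)$ in each factor $\mathrm{SL}_2$, where $u$ is a nonsquare unit. This preserves $\mu_a$. It exchanges the two $G(\mathbb Q_p)$-orbits in $C_a(\mathbb Q_p)$, because $u$ is not a norm from the ramified extension. The orbits containing rational points therefore carry exactly half of the mass of $\mu_a$. This cancels the factor $|\mathfrak A|=2$ in (4.1). ∎

The last step is an instance of the vanishing of the $\kappa$-part when the endoscopic group is ramified (*cf.* [K1, 7.5], [Ng, §10]).

## 5. Monodromy along a slice

We show in this section that, on every slice, almost all points are generic and have a short Euler product. Let $\mathbf T_t$ be the inverse image of the slice in $\mathbf T$.

**Lemma 5.1.** *Over any algebraically closed field of characteristic different from $2$, and for every $t$, the variety $\mathbf T_t$ is irreducible and $D$ does not vanish identically on it.*

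*Proof.* There is nothing to prove if $\Delta'$ is empty. Otherwise $\mathbf T_t$ is a product, over the simple factors, of hypersurfaces
$$\sum_{i=1}^r(z_i+z_i^{-1})=\text{constant}$$
in the spin torus $\{s^2=z_1\cdots z_r\}$, with $r\ge3$.

Project one of these hypersurfaces to $(z_3,\dots,z_r)$. A fibre of the torus has coordinates $(u,v)\in\mathbb G_m^2$, with $z_1=uv$ and $z_2=u/v$. The equation becomes
$$(u^2+1)(v^2+1)=\zeta uv,$$
where $\zeta$ is a nonconstant function of $(z_3,\dots,z_r)$. Every fibre is a curve, so every component of the hypersurface dominates the base.

If $\zeta\ne0,\pm4$, the coefficients of this quadratic in $v$ are coprime, and its discriminant $\zeta^2u^2-4(u^2+1)^2$ has simple roots. The general fibre is thus irreducible, and so is the hypersurface.

The hypersurface is stable under the Weyl group. If a root were trivial on it, all the conjugates of that root would be trivial too, and the hypersurface would be finite. ∎

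For $r=2$ the same equation is reducible when $\zeta=0,\pm4$. This is why we do not fix the trace in dimension four.

For $p\notin\Sigma$, put $\lambda_p(a)=\mathrm{tr}\,\rho_a(\mathrm{Frob}_p)$ if $p\nmid D(a)$, and $\lambda_p(a)=0$ otherwise. This depends only on $a$ modulo $p$.

**Lemma 5.2.** *For $p\notin\Sigma$ we have $\mathbb E_t(\mathbf 1_{p\mid D})\ll p^{-1}$ and $\mathbb E_t(\lambda_p)\ll p^{-1/2}$. If $p$ splits completely in $E_0$, every conjugacy class of $W$ is the class of Frobenius for a proportion $\gg1$ of the slice modulo $p$.*

*Proof.* The first assertion holds because $D(t,\cdot)$ is a nonzero polynomial modulo $p$, of bounded degree.

The Frobenius morphism of $\mathfrak c_{\mathbb F_p}$ lifts to $\mathbf T$ in the form $\mathrm{Fr}(\gamma)=z\,\iota(\gamma)^p$, where $z$ is central and $\iota$ is a diagram automorphism. Both are trivial if $p$ splits completely. A point $a\in\mathfrak c(\mathbb F_p)$ with $D(a)\ne0$ has $|W|$ preimages. Each is fixed by $w\mathrm{Fr}$ for exactly one $w$, and Frobenius then acts on the cocharacters of $T_a$ by $w\iota$.

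Each $w\mathrm{Fr}$ defines a form of $\mathbf T_t$ which splits over an extension of bounded degree. By Lemma 5.1 and the Lang–Weil estimate, this form has $p^{\dim\mathfrak c''}(1+O(p^{-1/2}))$ rational points with $D\ne0$. So $w$ is equidistributed in $W$, up to $O(p^{-1/2})$. Since $\sum_w\mathrm{tr}(w\iota)=0$, the lemma follows after enlarging $\Sigma$. ∎

We use the following theorem of Lemke Oliver and Smith [LS, §1.2]. *Fix $0<\varepsilon_1<1$ and a bound for the degree. There are constants $c_1,A_0>0$ and a set of "bad" fields, containing at most $Z^{\varepsilon_1+o(1)}$ fields of discriminant at most $Z$, with the following property. If $F'/\mathbb Q$ is a nontrivial Galois extension within the degree bound and is not bad, then every faithful irreducible character $\lambda$ of its Galois group satisfies*
$$\Big|\sum_{p\le H}\lambda(\mathrm{Frob}_p)\Big|\le\frac{H}{\log H}\,e^{-c_1\sqrt{\log H}}\qquad\text{for all }H\ge(\log|\mathrm{disc}\,F'|)^{A_0},\tag{5.1}$$
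*the sum being over unramified primes.*

By Lemma 2.1, we can choose $\varepsilon_1$ so that only $O(X^{1/4})$ bad fields occur among the $F_a$ with $|a|\le X^2$. Call $a$ *typical* if it is generic and $F_a$ is not bad. Let $\mathbf 1_{\rm typ}$ be the indicator function of the typical points. Fix $A_1>\max(A_0,2/\eta)$, and put
$$y=(\log X)^{A_1},\qquad\Pi_z(a)=\prod_{p\le z}\sigma_p(a).$$

**Proposition 5.3.** *There is $0<\delta<\delta_0$ such that $\langle1-\mathbf 1_{\rm typ}\rangle\ll X^{-\delta}$. Uniformly for typical $a$ with $|a|\le X^2$, we have $\mathfrak S(a)=(1+o(1))\,\Pi_y(a)$.*

*Proof.* Fix a conjugacy class of $W$. Let $Z(a)$ count the primes $p\le X^{\delta_0/2}$ outside $\Sigma$ which split completely in $E_0$, do not divide $D(a)$, and have Frobenius in this class. By Lemma 5.2,
$$\bar Z=\mathbb E_t(Z)\gg X^{\delta_0/2}/\log X.$$
Lemma 2.2, applied to products of two primes, gives $\langle(Z-\bar Z)^2\rangle\ll\bar Z$. Hence $\langle\mathbf 1_{Z=0}\rangle\ll1/\bar Z$.

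If $Z(a)\ne0$ for every class, then $a$ is regular, and the intersection of $W$ with the image of $\rho_a$ meets every conjugacy class of $W$. By Jordan's theorem this intersection is $W$, so $a$ is generic.

Next we bound the number of regular $a$ with $|a|\le X^2$ and a given field $F_a$. The element $\gamma$ defines a rational point of the quotient of $T_a$ by the centre of $G$, so the units $\alpha(\gamma)$ lie in $F_a$. They determine $a$ up to boundedly many choices.

A field of bounded degree contains only $(\log X)^{O(1)}$ units whose conjugates are at most $X^{O(1)}$. Indeed, two units whose logarithmic embeddings lie in the same unit cube have a quotient of bounded height and degree. So the bad fields account for at most $X^{1/4+o(1)}$ points. Since $\mathcal N\ge X^{1/2}$, the first assertion follows.

For typical $a$, Proposition 3.2 gives
$$\sum_{p>y}\log\sigma_p(a)=\sum_{p>y}\frac{\lambda_p(a)}p+O\big(y^{-\eta}\log X\big),$$
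because $D(a)$ has $O(\log X)$ prime factors. The representation $\rho_a$ of $\mathrm{Gal}(F_a/\mathbb Q)$ is faithful and irreducible. By (5.1) and partial summation, the right side is $o(1)$. ∎

## 6. The singular series

This section approximates $\mathfrak S$ by periodic functions, uniformly over all slices.

**Proposition 6.1.** *We have $\langle\mathbf 1_{\rm typ}\,\mathfrak S^2\rangle\ll1$ for large $X$. There is a sequence of periodic functions $\mathfrak S_j$ on $\Lambda$, independent of $\Psi_0$, such that*
$$\lim_{j\to\infty}\ \limsup_{X\to\infty}\ \sup_t\ \big\langle\mathbf 1_{\rm typ}\,|\mathfrak S-\mathfrak S_j|\big\rangle=0 .$$

*Proof.* For a sufficiently large constant $C$, define functions periodic modulo $p$ by
$$u_p=\lambda_p/p,\qquad r_p=C\,(p^{-2}+p^{-\eta}\mathbf 1_{p\mid D}),\qquad g_p=2u_p+r_p .$$
By Proposition 3.2, there is $z_0$ such that, for $p>z_0$, we have $|g_p|\le1$ everywhere, and at regular points
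$$|\log\sigma_p-u_p|\le r_p,\qquad\sigma_p^2\le1+g_p .$$
By Lemma 5.2, $\mathbb E_t(u_p)\ll p^{-3/2}$ and $\mathbb E_t(r_p)\ll p^{-1-\eta}$.

We first prove that
$$\langle\mathbf 1_{\rm typ}\,\Pi_z^2\rangle\ll1\qquad\text{uniformly for }z_0\le z\le y.\tag{6.1}$$
The primes $p\le z_0$ contribute a bounded factor. Expand $\prod_{z_0<p\le z}(1+g_p)=\sum_qg_q$, where $q$ is squarefree and $g_q=\prod_{p\mid q}g_p$. Put $s=1/(2A_1)$, which is less than $\eta$. At a regular point, the terms with $q>X^{\delta/2}$ contribute at most
$$X^{-s\delta/2}\prod_{z_0<p\le y}(1+p^s|g_p|)\le X^{-s\delta/2}\exp O\Big(y^s+\frac{\log X}{\log\log X}\Big)=o(1).$$

The sum of the other terms is bounded everywhere by $X^{\delta/2}$. By Proposition 5.3, we may remove the factor $\mathbf 1_{\rm typ}$ from it at a cost $O(X^{-\delta/2})$. Lemma 2.2 and the Chinese remainder theorem then bound its average by a constant times
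$$1+\prod_{p>z_0}\big(1+|\mathbb E_t(g_p)|\big)\ll1.$$
This proves (6.1). Taking $z=y$ and using Proposition 5.3 gives the first assertion.

Now fix $z\ge z_0$. Let
$$\Xi=\min\Big(1,\ \Big|\sum u_p\Big|+\sum r_p\Big),$$
the sums being over $z<p\le y$. At regular points we have $|\Pi_y-\Pi_z|\le(\Pi_y+\Pi_z)\,\Xi$. Lemma 2.2, with moduli at most $y^2$, gives
$$\langle\Xi^2\rangle\ll\Big\langle\Big(\sum u_p\Big)^2\Big\rangle+\Big\langle\sum r_p\Big\rangle\ll z^{-\eta}+o(1).$$
By the Cauchy–Schwarz inequality, (6.1) and Proposition 5.3,
$$\langle\mathbf 1_{\rm typ}\,|\mathfrak S-\Pi_z|\rangle\ll z^{-\eta/2}+o(1).$$

It remains to make $\Pi_z$ periodic. Replace it by $0$ on the set where $p^k\mid D(a)$ for some $p\le z$. The new function is periodic, because each $\sigma_p$ is locally constant on $\{D\ne0\}$.

On a slice, the density of the condition $p^k\mid D$ is a continuous function of $t\in\Lambda'\otimes\mathbb Z_p$. By Lemma 5.1 in characteristic zero, it decreases to $0$ as $k\to\infty$. By Dini's theorem the convergence is uniform in $t$. Since $\Pi_z$ is bounded for fixed $z$, Lemma 2.2 shows that the error tends to $0$ as $k\to\infty$. We obtain the sequence $\mathfrak S_j$ by letting $z$ increase and choosing $k$ large in terms of $z$. ∎

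## 7. Short intervals

We now return to the whole lattice $\Gamma$. Recall that a function on $\mathbb R$ is *uniformly almost periodic* if it is a uniform limit of trigonometric polynomials. Its averages over intervals converge uniformly to its mean as the length of the interval tends to infinity. The supremum of its absolute value equals the upper limit at $+\infty$.

**Theorem 7.1.** *There is a uniformly almost periodic function $g$, of mean $\int\theta\int h$, such that*
$$S(X)=X^{n-1+\epsilon}\big(g(X)+o(1)\big).$$
*It is constant if $d=4$ or if $G$ is of triality type.*

*Proof.* Consider one coset. By Proposition 3.3, the points with $J_a\ne0$, and those with $\Psi(R_Xa)\ne0$, lie on boundedly many slices, with $R_Xa''$ in a fixed compact set. Choose $\Psi_0\ge1$ on that set. Note that $X^{n/2}\mathcal N=X^{n-1+\epsilon}$.

By Propositions 4.1 and 5.3, the points which are not typical contribute $O(X^{n-1+\epsilon-\delta+o(1)})$. They include all the singular points.

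If $d=4$, the points having no simple prime $p\le z$ form a periodic set. Its density tends to $0$ as $z\to\infty$, because $\sum1/p$ diverges over the primes which split completely in $E_0$. By Proposition 4.1, the second moment in Proposition 6.1 and the Cauchy–Schwarz inequality, the typical points without a simple prime contribute $o(X^{n-1+\epsilon})$. This holds both for $\sum J_a$ and for $\sum\sigma_\infty(a)\mathfrak S(a)$.

Propositions 4.2, 3.3 and 6.1 therefore give, in all cases,
$$X^{-(n-1+\epsilon)}\sum_aJ_a=c\,\mathcal N^{-1}\sum_{a\ \rm typical}\mathfrak S(a)\,\Psi(R_Xa)+o(1).$$

Replace $\mathfrak S$ by $\mathfrak S_j$, and then restore the atypical points. The upper limit of the error tends to $0$ as $j\to\infty$. For a fixed modulus, Lemma 2.2 extends to continuous weights by uniform approximation, with error $o(1)$. The resulting expression is thus $c\,g_j(X)+o(1)$, where
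$$g_j(X)=\sum_{t\in\Lambda'}\mathbb E_t(\mathfrak S_j)\int_{\mathfrak c''(\mathbb R)}\Psi(t-X\mathbf e_1,a'')\,da''.$$
Here $\mathbf e_1$ is the first coordinate vector. If $\Delta'$ is empty, the first argument is absent and $g_j$ is constant.

Otherwise $g_j$ is the restriction to the line $\mathbb R\mathbf e_1$ of a continuous function on a torus $\mathfrak c'(\mathbb R)/q\Lambda'$. No nonzero rational linear form on $\mathfrak c'$ vanishes on $\mathbf e_1$, since $\Delta'$ is a single Galois orbit. So the line is dense in this torus. In either case $g_j$ is uniformly almost periodic, and its mean is $\int\Psi$ times the mean of $\mathfrak S_j$.

The upper limit of $|g_j-g_{j'}|$ at $+\infty$ tends to $0$ as $j,j'\to\infty$. Hence the $g_j$ converge uniformly on $\mathbb R$. Summing over the cosets, we obtain the theorem with a mean $c_\Gamma\int\theta\int h$, where $c_\Gamma$ does not depend on $\theta$ or $h$.

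To find $c_\Gamma$, take $h=1$ and $\int\theta=1$, and integrate $X^{-\epsilon}S(X)$ over $1\le X\le Z$. Comparison with the prime geodesic theorem $\psi(Z)\sim Z^n/n$ gives $c_\Gamma=1$. ∎

**Theorem 7.2.** *Let $\Gamma$ be a torsion-free congruence lattice in $\mathrm{SO}^\circ(d,1)$. Let $h$ be admissible, for example a continuous class function of the holonomy. As $X\to\infty$,*
$$\sum_{X<N(\gamma)\le X+Y}\ell_0(\gamma)\,h(\gamma)=\Big(\int h+o(1)\Big)\int_X^{X+Y}x^{d-2}\,dx$$
*in each of the following cases:*

1. *$d\ge5$ and $Y\to\infty$;*
2. *$d=4$ and $Y\ge X^\varepsilon$ for some fixed $\varepsilon>0$;*
3. *$G$ is of triality type and $Y>0$ is fixed.*

*Proof.* By linearity we may assume $h\ge0$.

In case (1), take $\theta$ supported in $[-1,1]$, with integral $1$. The left side lies between
$$\int_{X+1}^{X+Y-1}S(x)\,dx\qquad\text{and}\qquad\int_{X-1}^{X+Y+1}S(x)\,dx .$$
Cut these ranges into intervals of a large fixed length. On each of them $x^{n-1}$ is constant up to a factor $1+o(1)$, and the average of $g$ is uniformly close to $\int h$. The last, incomplete interval is negligible because $Y\to\infty$.

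In cases (2) and (3) the function $g$ is constant. Approximate the indicator function of an interval from above and below by functions $\theta$. This proves (3), and it proves the formula for $Y=X^\epsilon$ when $d=4$. For (2), take $\epsilon<\varepsilon$ and cut $[X,X+Y]$ into consecutive intervals $[x,x+x^\epsilon]$. ∎

In particular, for $d\ge5$ the gap which follows a length $\ell$ in the length spectrum is $O(e^{-\ell})$.

## 8. The case of $\mathrm{SO}(Q)$

We end by showing that bounded intervals do not suffice, in any dimension $d\ge4$. Let $F$ be a totally real field of degree $l$. Let $Q$ be a quadratic form over $F$, of signature $(d,1)$ at one real place and definite at the others. Take $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{Spin}(Q)$, and let $\Gamma$ be a torsion-free congruence lattice contained in $\mathrm{SO}(Q)(F)$.

In Lemma 1.1, choose each $g_j$ above the $l$-tuple of conjugates of $\pi(g_j)$. Then every continuous class function on the quotient $\mathrm{SO}(n)\times\mathrm{SO}(d+1)^{l-1}$ of $M$ is admissible. Let $h_0$ be the sum of the traces of the $l$ factors. The trace of $\gamma\in\Gamma$ is an integer of $F$, so for loxodromic $\gamma$,
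$$N(\gamma)+N(\gamma)^{-1}+h_0(\gamma)=\mathrm{Tr}_{F/\mathbb Q}(\mathrm{tr}\,\gamma)\in\mathbb Z.\tag{8.1}$$

Suppose for a moment that $F=\mathbb Q$ and that $\Gamma$ is trivial modulo $q$. The integer in (8.1) is then congruent to $d+1$ modulo $q$, and it differs from $N(\gamma)$ by less than $d$. So there are intervals of length $q-2d$, arbitrarily far out, which contain no norm. The following argument applies to every $F$ and every level. Write $e(x)=e^{2\pi ix}$.

**Lemma 8.1.** *For $k\ge3$ and every sufficiently large integer $\xi$, the integral $\int_{\mathrm{SO}(k)}e(-\xi\,\mathrm{tr}\,m)\,dm$ is nonzero.*

*Proof.* The critical points of the trace are the elements with $m^2=1$. They form the conjugacy classes of the matrices $\mathrm{diag}(-1_j,1_{k-j})$ with $j$ even, and the critical values are integers. The normal space to such a class is $\mathfrak{so}_j\oplus\mathfrak{so}_{k-j}$. The Hessian is positive definite on the first summand and negative definite on the second.

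By stationary phase, the leading term comes from the classes of least codimension, for which $j$ is nearest to $k/2$. If $k\not\equiv2\pmod4$, there is one such class, and its contribution is nonzero.

If $k\equiv2\pmod4$, there are two, with $j=k/2\pm1$. They are exchanged by $m\mapsto-m$, and their Hessians have signatures $\pm(k-1)$. For integral $\xi$, their leading terms add up to a nonzero multiple of $\cos(\pi(k-1)/4)$, which is not zero. ∎

**Theorem 8.2.** *For these lattices, $(*)$ is false for every fixed $Y>0$ which is not an integer.*

*Proof.* Let $\xi$ be a large integer. Apply Theorem 7.2 to $h=e(-\xi h_0)$, on dyadic intervals. By (8.1),
$$\sum_{N(\gamma)\le Z}\ell_0(\gamma)\,e(\xi N(\gamma))=\big(B_\xi+o(1)\big)\frac{Z^n}n,\qquad B_\xi=\int e(-\xi h_0),$$
and $B_\xi\ne0$ by Lemma 8.1.

Suppose that $(*)$ holds for the fixed number $Y$. Then
$$\int_0^Z\big(\psi(X+Y)-\psi(X)\big)\,e(\xi X)\,dX=o(Z^n).$$
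Exchanging the sum and the integral, we find that the left side equals
$$\Big(\int_{-Y}^0e(\xi u)\,du\Big)\sum_{N(\gamma)\le Z}\ell_0(\gamma)\,e(\xi N(\gamma))+O(Z^{n-1}).$$
Hence $\int_{-Y}^0e(\xi u)\,du=0$, that is, $\xi Y\in\mathbb Z$. Two consecutive values of $\xi$ give $Y\in\mathbb Z$. ∎
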